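\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection.\alph{equation}}
\def\EE{\mathcal{E}}
\def\KK{\mathcal{K}}
\def\NN{\mathcal{N}}
\def\TT{\mathcal{T}}
\def\ZZ{\mathcal{Z}}
\begin{document}
\title[Weak coupling asymptotics]{Weak Coupling Asymptotics and Borel Summability for the Lieb--Liniger and Gaudin--Yang Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ground state energies of the one-dimensional Bose and Fermi gases with contact interaction are shown to have complete weak coupling expansions. After normalization, every coefficient is a rational polynomial in odd zeta values. The factorial growth of the coefficients is determined with its exact constant. The energy of the repulsive Fermi gas is proved to be the Borel sum of its expansion. The energies of the Bose gas and of the attractive Fermi gas are recovered from convergent series of lateral Borel sums.
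\end{abstract}
\maketitle

\section{Introduction}
Let $B>0$ and let $V$ be an even integrable function on $\mathbb{R}$ with Fourier transform $\hat V(\omega)=\int e^{i\omega x}V(x)dx$. We consider the equation
\begin{equation}\label{eq-main}
f(x)+\int_{-B}^BV(x-y)f(y)\,dy=1\quad\text{for}\quad|x|\le B
\end{equation}
and the moments $M_j:=\int_{-B}^Bx^jf(x)dx$. Three kernels will concern us. Each comes with a coupling $\gamma$ and an energy $\epsilon$:
$$\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c|c}
&1+\hat V(\omega)&\gamma&\epsilon\\ \hline
\text{Bose}&1-e^{-|\omega|}&2\pi/M_0&\gamma^3M_2/(2\pi)\\
\text{attractive Fermi}&1+e^{-|\omega|}&\pi/(2M_0)&2\gamma^3M_2/\pi-\gamma^2/4\\
\text{repulsive Fermi}&(1+e^{-|\omega|})^{-1}&2\pi/M_0&\gamma^3M_2/(2\pi)
\end{array}$$
In each case the operator in (\ref{eq-main}) is a positive definite compact perturbation of the identity. So there is exactly one solution, and it is smooth and even. The coupling $\gamma$ decreases to $0$ as $B$ increases to $\infty$.

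These are the Bethe ansatz equations of Lieb and Liniger \cite{LL}, Gaudin \cite{Ga}, and Yang \cite{Ya} for the Hamiltonian $-\sum\partial_j^2\pm2c\sum_{i<j}\delta(x_i-x_j)$. The particles are repulsive bosons, or spin $\frac12$ fermions with zero magnetization. If $n$ is the density, then $\gamma=c/n$ and the ground state energy per unit length is $n^3\epsilon(\gamma)$. We take the table as the definition of $\epsilon$.

Equation (\ref{eq-main}) is a problem of mixed type. One prescribes $f+V*f$ on the interval and $f=0$ on its complement, and the two conditions meet at $\pm B$. The Bose case is also the reduced form of a classical mixed boundary value problem. Love \cite{Lo} showed that two coaxial unit discs at distance $\delta=1/B$ form a condenser of capacity $C(\delta)=\delta M_0/(2\pi)$. We refer to \cite{FLM} for a survey.

We introduce a small parameter $g$ and a normalized energy $\EE$:
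$$\renewcommand{\arraystretch}{1.4}
\begin{array}{llll}
\text{Bose:}&\nu:=\frac12,&g:=\sqrt\gamma/(8\pi),&\epsilon=\gamma\EE+\frac16\gamma^2,\\
\text{attractive Fermi:}&\nu:=0,&g:=\gamma/\pi^2,&\epsilon=\frac1{12}(\pi^2\EE-\gamma^2),\\
\text{repulsive Fermi:}&\nu:=0,&g:=-\gamma/\pi^2,&\epsilon=\frac1{12}(\pi^2\EE-\gamma^2).
\end{array}$$
A series $\sum a_ng^n$ is {\it Borel summable in the direction $\vartheta$} if $b(x):=\sum_{n\ge1}a_nx^{n-1}/(n-1)!$ converges near $0$ and extends holomorphically, with at most exponential growth, to a sector about $\arg x=\vartheta$. Its {\it Borel sum} is then $a_0+\int_0^{\infty e^{i\vartheta}}e^{-x/g}b(x)dx$.

\begin{theorem}\label{thm-1}
There is a sequence $a_n$ for the Bose gas, and a single sequence $a_n$ for the two Fermi gases, with the following properties.
\begin{enumerate}
\item As $\gamma\downarrow0$, there is a complete asymptotic expansion $\EE\sim\sum_{n\ge0}a_ng^n$.
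\item This series is Borel summable in every direction $\vartheta\in(0,2\pi)$.
\item For the Bose gas and the attractive Fermi gas, and for small $\gamma$,
$$\EE=\sum_{m=0}^\infty\EE_m(g)\left(g^{-1-2\nu}e^{-1/g}\right)^m\quad\text{with}\quad|\EE_m(g)|\le C^{m+1}.$$
Each $\EE_m$ is the Borel sum in the direction $\pi/4$ of a power series which is Borel summable in all directions $\vartheta\in(0,\pi)$. For $m=0$ this series is $\sum a_ng^n$.
\item For the repulsive Fermi gas and small $\gamma$, $\EE$ is equal to the Borel sum of $\sum a_ng^n$ in the direction $\pi$.
\end{enumerate}
\end{theorem}

Let $\ZZ:=\mathbb{Q}[\zeta(3),\zeta(5),\zeta(7),\dots]$.

\begin{theorem}\label{thm-2}
The coefficients of Theorem \ref{thm-1} satisfy:
\begin{enumerate}
\item $a_n\in\ZZ$ for every $n$.
\item For the Bose gas, $a_0=1$, $a_1=-\frac{32}3$, $a_2=-64$, $a_3=192\zeta(3)-256$.
\item For the Fermi gases, $a_0=1$, $a_1=-6$, $a_2=0$, $a_3=-12\zeta(3)$.
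\item For the Bose gas, $a_n=-\frac{512}{\pi e^4}\,(n-1)!\,\{1+O(n^{-1})\}$.
\item For the Fermi gases, $a_n=-\frac{12}{\pi}\,(n-2)!\,\{1+O(n^{-1})\}$.
\end{enumerate}
\end{theorem}

Thus both series diverge. Their Borel transforms are holomorphic on $\mathbb{C}-[1,\infty)$ and singular at $1$. In the original variable, Assertion (2) reads
$$\epsilon=\gamma-\frac4{3\pi}\gamma^{3/2}+\Big(\frac16-\frac1{\pi^2}\Big)\gamma^2+\frac{3\zeta(3)-4}{8\pi^3}\gamma^{5/2}+O(\gamma^3).$$
The proof also extends Kirchhoff's formula for the condenser to all orders.

\begin{corollary}\label{cor}
Let $\ell$ be the large solution of $\ell-2\log(4\ell)-2=4\pi/\delta$. As $\delta\downarrow0$, there is a complete expansion in powers of $\ell^{-1}$, with coefficients in $\ZZ$:
$$64\pi^2\delta^{-1}C(\delta)\sim\ell^2-8\ell-4+(4-12\zeta(3))\ell^{-1}+\cdots.$$
\end{corollary}

\begin{remark}\rm The exact representations in Theorem \ref{thm-1} are proved only for small $\gamma$. We do not continue the Borel transform across $[1,\infty)$.
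\end{remark}

Hutson \cite{Hu} proved Kirchhoff's two-term formula. The third coefficient of the Bose energy was derived by Popov \cite{Po} and by Tracy and Widom \cite{TW}, who also treated the Fermi gas. Prolhac \cite{Pr} found the odd zeta values numerically, and Lang \cite{La} formulated conjectures on the structure of the series. Mari\~no and Reis \cite{MR1,MR2} computed many coefficients by the formal matching method of Volin \cite{Vo} and inferred the factorial growth from these data; see \cite{RR} for the condenser. Exponentially small terms were obtained by Wiener--Hopf methods in \cite{MMR}. The closest work is that of Bajnok, Balog, Heged\H us, and Vona \cite{BBHV1,BBHV2}. They remove the logarithms by a running coupling, construct the complete formal trans-series, and test its lateral Borel sum numerically. The values in Theorem \ref{thm-2} (2,3) are therefore known, and the form of the other assertions was predicted. To our knowledge, the summability, the equality of the sums with the energy, the arithmetic statement for all $n$, and the large order formulas have not been proved before.

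The plan of the proof has a parallel in the work of van den Berg, Gilkey, Kirsten, and Kozlov \cite{BGKK} on the heat equation with Zaremba boundary conditions. One solves a model problem where the two conditions meet, joins it to an outer solution, removes the mismatch order by order, and controls the remainder by a single estimate. Explicit special functions then supply the coefficients. In our setting the singular exponent of the model problem is not a fixed half-integer. It is $\nu+s$, where $s$ is the transform variable. We therefore solve the outer problem by Kummer functions whose parameter depends on $s$. This makes the matching exact, so that exponentially small terms remain visible. Kummer functions with variable parameters were used for other integral operators in \cite{KKMST,Ko}, and Section \ref{sec-4} is a version of the small norm argument of Deift and Zhou \cite{DZ}.

The paper is arranged as follows. Section \ref{sec-2} treats the model problems. In Section \ref{sec-3}, we express the energy in terms of one holomorphic function and, granting its expansion, derive Theorem \ref{thm-2} (1--3) and Corollary \ref{cor}. Section \ref{sec-4} contains the function spaces and the basic estimate. In Section \ref{sec-5}, we justify the expansion and prove Theorem \ref{thm-1}. Section \ref{sec-6} gives Theorem \ref{thm-2} (4,5). The repulsive Fermi gas is treated in Section \ref{sec-rep}; elsewhere $\nu=0$ refers to the attractive gas.

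\section{Model problems}\label{sec-2}

\subsection{The half-line}
Let $L:=4\pi B$. Put $\phi(x):=f(x/2\pi)$ for $|x|\le L/2$, and $\phi:=0$ otherwise. The transform
$$\Phi(s):=\int e^{sx}\phi(x)dx=\Phi_0+\Phi_2s^2+\cdots$$
is entire and even, with $\Phi_0=2\pi M_0$ and $\Phi_2=4\pi^3M_2$. Set
$$\sigma_\pm(s):=1+e^{\pm2\pi i(s-\nu)}\quad\text{and}\quad K(s):=\frac{\sqrt{2\pi}\,s^{\nu+s}e^{-s}}{\Gamma(\frac12+\nu+s)}.$$
Then $1+\hat V(2\pi\omega)=\sigma_\pm(i\omega)$ for $\pm\omega>0$. The reflection formula gives
\begin{equation}\label{eq-fac}
K(s)K(e^{\mp i\pi}s)=\sigma_\pm(s)=2e^{\pm i\pi(s-\nu)}\cos\pi(s-\nu),
\end{equation}
and $K(s)\to1$ as $s\to\infty$ in $\operatorname{Re}s\ge0$. This is the Wiener--Hopf factorization which solves the problem on a half-line.

The left side of (\ref{eq-main}), in the rescaled variable, equals $r(|x|-L/2)$ for $|x|>L/2$, where $r$ and $r'$ are integrable. Let $y(s):=1-s\int_0^\infty e^{-sx}r(x)dx$. This function is holomorphic for $\operatorname{Re}s>0$ and is bounded and continuous for $\operatorname{Re}s\ge0$. Moreover $y(0)=1$. The Fourier transform of (\ref{eq-main}) is
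$$s\sigma_\pm(s)\Phi(s)=e^{Ls/2}y(-s)-e^{-Ls/2}y(s)\quad\text{for}\quad s\in\pm i\mathbb{R}_+.$$
With $u:=y/K$ and $\KK(s):=e^{-Ls/2}K(s)$, this takes the two equivalent forms
\begin{equation}\label{eq-u}
s\Phi(s)=\frac{u(-s)}{\KK(s)}-\frac{u(s)}{\KK(-s)},\qquad u(-s)=s\KK(s)\Phi(s)+\frac{\KK(s)^2}{\sigma_\pm(s)}u(s).
\end{equation}
We use the second form for $\operatorname{Re}s>0$ and $\pm(\arg s-\pi/4)>0$. It continues $u$ meromorphically to the plane cut along $-e^{i\pi/4}\mathbb{R}_+$. We call the result the {\it physical solution}.

\subsection{Complex parameters}
Let $\mu:=4$ if $\nu=\frac12$, and $\mu:=\frac14$ if $\nu=0$. Replace $L$ by the large parameter $\ell$ defined by
$$L=\ell-2\log(\mu\ell)-2,$$
and write $z:=\ell s$. Then
\begin{equation}\label{eq-K}
\KK(s)=\frac{\sqrt{2\pi}\,s^\nu e^{-z/2}(\mu z)^s}{\Gamma(\frac12+\nu+s)}.
\end{equation}
We take this as the definition of $\KK$ for complex $\ell$.

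Fix $\alpha\in\mathbb{R}$ and a small $\eta>0$. We say that $\ell$ is {\it admissible for $\alpha$} if $|\alpha+\arg\ell|\le\pi/2-\eta$ and $|\ell|$ is sufficiently large. Constants may depend on $\alpha$ and $\eta$. Let $\Gamma_\alpha:=e^{i\alpha}\mathbb{R}_+$, oriented outwards. Functions of $s$ are considered on the sheet
$$S_\alpha:=\{s:|\arg s-\alpha|<\pi\},$$
with $\log z=\log\ell+\log s$. Thus $-s$ means $e^{\mp i\pi}s$ when $\pm(\arg s-\alpha)>0$. We write $[F]$ for the boundary value of $F$ on $\Gamma_\alpha$ from the side $\arg s>\alpha$, minus the value from the other side. Put
$$J(s):=\KK(s)^2\big(\sigma_+(s)^{-1}-\sigma_-(s)^{-1}\big)=-i\,\KK(s)^2\tan\pi(s-\nu).$$
We shall study functions on $S_\alpha$, with continuous boundary values, for which
\begin{equation}\label{eq-jump}
[u(-s)]=J(s)u(s)\ \text{ on }\Gamma_\alpha,\qquad\lim_{s\to0}s^\nu u(s)\ \text{ exists}.
\end{equation}
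The physical solution satisfies (\ref{eq-jump}) with $\alpha=\pi/4$. This follows from (\ref{eq-u}), since $\KK^2/\sigma_\pm\to e^{\pm i\pi\nu}$ as $s\to0$.

\subsection{The outer problem}
Small $s$ corresponds to large distances from the endpoints. We now find all solutions of (\ref{eq-jump}) near $s=0$. The Taylor series of $\log\Gamma$ at $1$ and at $\frac12$ give, for $|s|<\frac12$,
\begin{equation}\label{eq-T}
\frac{\Gamma(1+s)}{\Gamma(\frac12+s)}=4^s\sqrt{s\cot\pi s}\;e^{T(s)},\qquad T(s):=\sum_{j=3,5,7,\dots}\frac{2^j-2}{j}\zeta(j)s^j.
\end{equation}
Let $\chi(s):=(2\pi s/\sin2\pi s)^{1/2}$, and set
$$\begin{array}{lll}
E(s):=(1+2s)e^{-T(s)},&n_0:=\sqrt{\ell/8}&\text{if }\nu=\frac12,\\
E(s):=e^{T(s)},&n_0:=1/\sqrt2&\text{if }\nu=0.
\end{array}$$
With the Kummer functions $M$ and $U$, define
\begin{align*}
p(s)&:=z^{\nu-s}U(\nu-s,1+2\nu,z),\\
q(s)&:=(\nu+s)\frac{E(-s)}{E(s)}\,z^{\nu-s}U(1+\nu-s,1+2\nu,z),\\
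G(s)&:=e^{-z/2}M(\nu-s,1+2\nu,z).
\end{align*}
On $S_\alpha$ we have $|\arg z|\le3\pi/2-\eta$. The large argument expansion of $U$ \cite[13.7.3]{DLMF} therefore gives $p\sim\sum_{j\ge0}p_j\ell^{-j}$ and $q\sim\sum_{j\ge1}q_j\ell^{-j}$, uniformly for $\frac14\le|s|\le\frac13$. Here
\begin{equation}\label{eq-pq}
p_j=\frac{(\nu-s)_j(-\nu-s)_j}{j!\,(-s)^j},\qquad
q_{j+1}=\frac{(\nu+s)E(-s)}{sE(s)}\cdot\frac{(1+\nu-s)_j(1-\nu-s)_j}{j!\,(-s)^j}.
\end{equation}
The series of $U$ at the origin \cite[13.2.9]{DLMF} gives the behaviour as $s\to0$ for fixed $\ell$:
\begin{equation}\label{eq-zero}
p\sim q\sim(\pi z)^{-1/2}\ \text{ if }\nu=\tfrac12,\qquad p\to1,\ \ q\to0\ \text{ if }\nu=0.
\end{equation}

\begin{lemma}\label{lem-1}
For $|s|<\frac12$,
\begin{equation}\label{eq-conn}
\frac{p(s)}{\KK(-s)}-\frac{q(-s)}{\KK(s)}=n_0\chi(s)E(s)G(s).
\end{equation}
Consequently $[q(-s)]=J(s)p(s)$ and $[p(-s)]=J(s)q(s)$.
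\end{lemma}

\begin{proof}
Write $\KK(s)=k(s)z^{\nu+s}e^{-z/2}/\Gamma(1+\nu+s)$, so that
$$k(s)=\sqrt{2\pi}\,\ell^{-\nu}\mu^s\,\Gamma(1+\nu+s)/\Gamma(\tfrac12+\nu+s).$$
By (\ref{eq-T}), $k/E$ is even and $kz^{2\nu}=2n_0\chi E\cos\pi(s-\nu)$. Kummer's connection formula \cite[13.2.41]{DLMF} states that
\begin{align*}
e^{\pm i\pi(s-\nu)}M(\nu-s,1+2\nu,z)&=\frac{U(\nu-s,1+2\nu,z)}{\Gamma(1+\nu+s)}\\
&\quad-(-1)^{2\nu}e^z\,\frac{U(1+\nu+s,1+2\nu,e^{\mp i\pi}z)}{\Gamma(\nu-s)}.
\end{align*}
Multiply by $k(s)z^{2\nu}e^{-z/2}$. The left side becomes $\sigma_\pm n_0\chi EG$, and the right side becomes $\KK(s)p(s)-\KK(-s)q(-s)$. Since $\sigma_\pm=\KK(s)\KK(-s)$ by (\ref{eq-fac}), we obtain (\ref{eq-conn}). Finally $[\KK(s)/\KK(-s)]=J(s)$. The jump relations thus follow from (\ref{eq-conn}) at $s$ and at $-s$.
\end{proof}

\begin{lemma}\label{lem-2}
Let $\ell$ be admissible. The holomorphic solutions of (\ref{eq-jump}) in $S_\alpha\cap\{|s|<\frac13\}$ are exactly the functions
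\begin{equation}\label{eq-h}
u(s)=h(s)p(s)+h(-s)q(s),
\end{equation}
where $h$ is holomorphic in the disc $|s|<\frac13$. The function $h$ is determined by $u$.
\end{lemma}

\begin{proof}
These functions are solutions by Lemma \ref{lem-1} and (\ref{eq-zero}). Conversely, let $u$ be a solution. Put
$$\Delta(s):=p(s)p(-s)-q(s)q(-s),\qquad W(s):=u(s)p(-s)-u(-s)q(s).$$
By Lemma \ref{lem-1}, neither function jumps across $\pm\Gamma_\alpha$. Both are $o(|s|^{-1})$ at $0$; when $\nu=\frac12$, this is because the leading terms in (\ref{eq-zero}) cancel. Hence both are holomorphic in the disc. We have $\Delta=1+O(\ell^{-1})$ on $|s|=\frac13$, and so throughout the disc. Solving (\ref{eq-h}) together with the same equation at $-s$ gives $h=W/\Delta$.
\end{proof}

\section{Universal expressions for the coefficients}\label{sec-3}
Given $h$ with $h(0)\ne0$, set
$$H(s):=E(s)h(s)/h(0)=1+H_1s+H_2s^2+H_3s^3+\cdots.$$
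Apply Lemma \ref{lem-2} to the physical solution. Since $Ku=y\to1$ at the origin, (\ref{eq-zero}) gives $h(0)=n_0$. Equations (\ref{eq-u}) and (\ref{eq-conn}) now yield the exact formula
\begin{equation}\label{eq-Phi}
s\Phi(s)=n_0^2\,\chi(s)\big\{H(-s)G(-s)-H(s)G(s)\big\}.
\end{equation}
Modulo $s^4$, we have $\chi=1+\frac13\pi^2s^2$ and
$$G=\begin{cases}1-\frac\ell4s+(\frac{\ell^2}{16}-\frac\ell2)s^2+(\frac{\ell^2}{12}-\frac{\ell^3}{128})s^3&\text{if }\nu=\frac12,\\[2pt]
1-\frac\ell2s+(\frac{\ell^2}8-\ell)s^2+(\frac{\ell^2}4-\frac{\ell^3}{48})s^3&\text{if }\nu=0.\end{cases}$$
Let $\Psi:=\Phi_2-\frac13\pi^2\Phi_0$ be the coefficient of $s^2$ in $\Phi/\chi$. The definitions in the Introduction become
\begin{equation}\label{eq-norm}
g^{-2}=16\Phi_0,\ \ \EE=512g^4\Psi\ \ (\nu=\tfrac12);\qquad g^{-1}=\Phi_0,\ \ \EE=6g^3\Psi\ \ (\nu=0).
\end{equation}
The factor $\chi$ contributes exactly $\frac16\gamma^2$ to $\epsilon$, and it has dropped out of $\EE$. We obtain
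\begin{equation}\label{eq-DN}
g^{-1}=D(\ell,H)\quad\text{and}\quad\EE=g^{3+2\nu}N(\ell,H).
\end{equation}
For $\nu=\frac12$, the functions $D$ and $N$ are
$$D=\ell\sqrt{1-4H_1/\ell},\qquad N=\ell^4-\tfrac{32}3\ell^3-(8\ell^3-64\ell^2)H_1+32\ell^2H_2-128\ell H_3.$$
For $\nu=0$, they are
$$D=\tfrac12\ell-H_1,\qquad N=\tfrac18\ell^3-\tfrac32\ell^2-(\tfrac34\ell^2-6\ell)H_1+3\ell H_2-6H_3.$$

Let $\{\cdot\}_{>0}$ denote the part of a Laurent series with positive powers of $s$. Define
\begin{equation}\label{eq-rec}
h_0:=1,\qquad h_n(s):=-\sum_{j=1}^n\big\{h_{n-j}(s)p_j(s)+h_{n-j}(-s)q_j(s)\big\}_{>0}.
\end{equation}
Theorem \ref{thm-5} below shows that $h/h(0)\sim\sum h_nv^n$, where $v:=\ell^{-1}$. We grant this for the rest of the section.

By (\ref{eq-T}) and (\ref{eq-pq}), the functions $E$, $p_j$, and $q_j$ are meromorphic at $0$ with Laurent coefficients in $\ZZ$. By induction, the Taylor coefficients of $h_n$ lie in $\ZZ$. Hence the expansions of $H_j$, $g$, and $\EE$ belong to $\ZZ[[v]]$. The expansion of $g$ begins with $v$ or with $2v$, so it can be inverted in $\ZZ[[g]]$. This proves Theorem \ref{thm-2} (1).

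For $\nu=\frac12$, the recursion gives $h_1=s-2\zeta(3)s^2+O(s^3)$ and $h_2=(3\zeta(3)-1)s+O(s^2)$. Therefore
\begin{align*}
&H_1=2+v+(3\zeta(3)-1)v^2+O(v^3),\\
&H_2=(2-2\zeta(3))v+O(v^2),\qquad H_3=-2\zeta(3)+O(v),\\
&g^{-2}=\ell^2-8\ell-4+(4-12\zeta(3))v+O(v^2),\\
&N=\ell^4-\tfrac{80}3\ell^3+120\ell^2+(136+168\zeta(3))\ell+O(1),\\
&\EE=1-\tfrac{32}3v-\tfrac{320}3v^2+(192\zeta(3)-\tfrac{3136}3)v^3+O(v^4).
\end{align*}
Substituting $v=g-4g^2+6g^3+O(g^4)$ gives Theorem \ref{thm-2} (2). Corollary \ref{cor} follows as well, because $64\pi^2C(\delta)/\delta=g^{-2}$.

For $\nu=0$, we find $h_1=s+O(s^3)$ and $h_2=3s+O(s^2)$. Thus
$$H_1=v+3v^2+O(v^3),\qquad H_2=O(v^2),\qquad H_3=2\zeta(3)+O(v),$$
and so $N=D^3-6D^2-12\zeta(3)+O(v)$. This gives Theorem \ref{thm-2} (3).

\section{Function spaces and the matching equation}\label{sec-4}
Let $s_n:=n+\nu-\frac12$ for $n\ge1$. The only poles of $J$ lie over the points $s_n$, since the poles of the tangent on the negative axis are cancelled by zeros of $\KK^2$. The residue at $s_n$ is $-\KK(s_n)^2/(\pi i)$.

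By Stirling's formula and the reflection formula, $s^s/\Gamma(\frac12+\nu+s)=O(e^{C|s|})$ when $\arg s$ is bounded. Hence there is $c_0>0$ so that
\begin{equation}\label{eq-J}
|J(s)|\le\exp\big(-\operatorname{Re}z+C|s|\log|\ell|\big)\le e^{-c_0|\ell||s|}
\end{equation}
whenever $|\ell|$ is large, $|\arg z|\le\pi/2-\eta$, $|s|\ge\frac14$, and $|s-s_n|\ge\frac18$ for all $n$.

\begin{definition}\label{def}\rm
Let $\tau=(\tau_n)$ be a sequence with $\|\tau\|:=\sum|\tau_n|<\infty$. Assume that $\alpha\notin\pi\mathbb{Z}$, or that $\alpha=\pi$ and $\tau=0$. Let $\NN(\alpha,\ell,\tau)$ be the space of meromorphic functions $u$ on $S_\alpha$ such that:
\begin{enumerate}
\item $u$ satisfies (\ref{eq-jump}).
\item The only possible poles of $u$ are simple poles at the points $-s_n$, and $\operatorname{Res}_{s=s_n}u(-s)=\tau_nu(s_n)$.
\item $u$ is bounded on the set where $|s|\ge\frac14$ and $|s+s_n|\ge\frac18$ for all $n$.
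\end{enumerate}
\end{definition}

The functions $J$, $p$, and $q$ depend only on the point $s$ and on $\log z$. So nothing changes if $(\alpha,\arg\ell)$ is replaced by $(\alpha+2\pi,\arg\ell-2\pi)$.

The numbers $s_n/s_1$ are integers. For small complex $t$, put
$$\tau_n(t):=-i\,s_n^{2\nu+2s_n}\,\Gamma(\tfrac12+\nu+s_n)^{-2}\,t^{s_n/s_1}.$$
This summable sequence depends holomorphically on $t$. We have $\tau_1(t)=-is_1t$, and the remaining terms have norm $O(t^2)$. By (\ref{eq-K}),
\begin{equation}\label{eq-t}
\frac{\KK(s_n)^2}{2\pi i}=\tau_n(t_\ell)\quad\text{where}\quad t_\ell:=(\mu\ell)^{2s_1}e^{-s_1\ell}.
\end{equation}
The function $se^{-Ls/2}\Phi(s)$ is bounded for $\operatorname{Re}s\ge0$, and $\sigma_-'(s_n)=2\pi i$. It follows from (\ref{eq-u}) that the physical solution belongs to $\NN(\pi/4,\ell,\tau(t_\ell))$.

Let $\mathcal{C}$ be the circle $|s|=\frac14$, oriented counterclockwise, and let $\Gamma'$ be the part of $\Gamma_\alpha$ outside $\mathcal{C}$. Let $X$ be the Banach space of functions on $\mathcal{C}\sqcup\Gamma'\sqcup\{s_n\}$ with the norm
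$$\|R\|_X:=\|R\|_{L^2(\mathcal{C})}+\|R/s\|_{L^2(\Gamma')}+\sup_n|R(s_n)|.$$
We omit the points $s_n$ if $\alpha=\pi$. Define
\begin{equation}\label{eq-op}
\begin{split}
(\TT R)(s):={}&-\frac1{2\pi i}\oint_{\mathcal{C}}\frac{R(w)(p(w)-1)+R(-w)q(w)}{w-s}\,dw\\
&+\frac1{2\pi i}\int_{\Gamma'}\frac{J(w)R(w)}{w+s}\,dw-\sum_n\frac{\tau_nR(s_n)}{s+s_n}.
\end{split}
\end{equation}
On $\mathcal{C}$ we take the boundary value from inside.

The Cauchy operator is bounded on $L^2(\mathcal{C}\cup\Gamma'\cup-\Gamma')$; see \cite{BK}. By (\ref{eq-pq}) and (\ref{eq-J}), the three terms of $\TT$ have operator norms on $X$ which are, respectively,
\begin{equation}\label{eq-est}
O(|\ell|^{-1}),\qquad O(e^{-c_1|\ell|}),\qquad O(\|\tau\|),
\end{equation}
with $c_1>0$. Thus $\|\TT\|\le\frac12$ for admissible $\ell$ and small $\tau$.

\begin{prop}\label{prop}
Let $\ell$ be admissible and let $\tau$ be small. Then $\NN(\alpha,\ell,\tau)$ has dimension one. It has a generator $u$ such that the function equal to $h$ inside $\mathcal{C}$ and to $u$ outside $\mathcal{C}$ is the solution of
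\begin{equation}\label{eq-R}
R=1+\TT R.
\end{equation}
\end{prop}

\begin{proof}
Let $u\in\NN(\alpha,\ell,\tau)$. Define $h$ by Lemma \ref{lem-2}, and define $R$ as in the statement. By (\ref{eq-h}) and Definition \ref{def}, the functions $R$ and $\TT R$ have the same jumps on $\mathcal{C}$ and $-\Gamma'$, and the same poles. At the point where these curves meet, their difference is at worst logarithmically unbounded. So $R-\TT R$ is entire. It is bounded by Definition \ref{def} (3) and (\ref{eq-J}), and is therefore constant. If the constant is zero, then $R=0$, since $\|\TT\|<1$. Thus the dimension is at most one.

Conversely, solve (\ref{eq-R}) in $X$ and use its right side to define $R$ off $\mathcal{C}\cup-\Gamma'$. Let $h:=R$ inside $\mathcal{C}$ and $u:=R$ outside. Outside $\mathcal{C}$, the function $u$ has the required jump and poles, and the required bound at infinity. On $\mathcal{C}$, the $L^2$ boundary values satisfy (\ref{eq-h}). Form the quotient $W/\Delta$ of Lemma \ref{lem-2} in $\frac14<|s|<\frac13$. It has no jump across $\pm\Gamma'$, and its boundary values on $\mathcal{C}$ are those of $h$. Cauchy integrals of $L^2$ densities belong to the Smirnov class $E^2$ of the adjacent regions, so Morera's theorem applies. Hence $h$ extends holomorphically to $|s|<\frac13$. Formula (\ref{eq-h}) then extends $u$ to a non-zero element of $\NN(\alpha,\ell,\tau)$.
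\end{proof}

We have $h=1+O(|\ell|^{-1}+\|\tau\|)$ for $|s|\le\frac18$. Let $H^\alpha(\ell,\tau)$ denote the corresponding function $H=Eh/h(0)$ on this disc. It is bounded and holomorphic in $(\ell,\tau)$.

\begin{lemma}\label{lem-rot}
Let $\ell$ be admissible for both $\alpha$ and $\alpha'$, where $\alpha<\alpha'$.
\begin{enumerate}
\item If $\alpha,\alpha'\in(0,\pi)$, or if $\tau=0$ and $\alpha,\alpha'\in(0,2\pi)$, then $H^\alpha(\ell,\tau)=H^{\alpha'}(\ell,\tau)$.
\item For $\alpha=-\pi/4$ and $\alpha'=\pi/4$, we have $H^{\alpha}(\ell,0)=H^{\alpha'}(\ell,2\tau(t_\ell))$.
\item In all cases $H^\alpha(\ell,\tau)-H^{\alpha'}(\ell,\tau)=O(e^{-c_2|\ell|})$ with $c_2>0$, uniformly in $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\alpha'-\alpha<\pi$. Given $u\in\NN(\alpha,\ell,\tau)$, set
$$\tilde u(-s):=u(-s)-J(s)u(s)\quad\text{for}\quad\alpha<\arg s<\alpha',$$
and let $\tilde u:=u$ elsewhere. This is the meromorphic continuation of $u$ to $S_{\alpha'}$, and it has the required jump on $\Gamma_{\alpha'}$. Near $0$ it is still given by (\ref{eq-h}), with the same $h$. The bound at infinity persists by (\ref{eq-J}). In case (1), the poles and their conditions are unchanged. In case (2), $\tilde u(-s)$ acquires at $s_n$ the residue $\KK(s_n)^2u(s_n)/(\pi i)=2\tau_n(t_\ell)u(s_n)$. This proves the first two assertions.

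On $\mathcal{C}$, the two determinations of $p(-s)$ and $q(-s)$ differ only for $\alpha<\arg s<\alpha'$. There the differences are $Jq$ and $Jp$, which are exponentially small. The integrals over the rays in (\ref{eq-op}) are also exponentially small. So the restrictions of the two solutions to $\mathcal{C}\cup\{s_n\}$ satisfy the same contractive equation, up to an exponentially small error. Assertion (3) follows.
\end{proof}

\section{A theorem on asymptotics}\label{sec-5}

\subsection{The power series}
The next result completes the arguments of Section \ref{sec-3}.

\begin{theorem}\label{thm-5}
As $\ell\to\infty$ through admissible values, $H^\alpha(\ell,0)\sim E\sum_{n\ge0}h_n\ell^{-n}$ uniformly for $|s|\le\frac18$. The function $H$ of the physical solution has the same expansion.
\end{theorem}

\begin{proof}
Let $\Pi$ be the projection of $L^2(\mathcal{C})$ onto the non-negative powers of $s$. For $\tau=0$, Equations (\ref{eq-est}) and (\ref{eq-R}) give
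$$h=1-\Pi\big(h(s)(p(s)-1)+h(-s)q(s)\big)+O(e^{-c_1|\ell|})\quad\text{in }L^2(\mathcal{C}).$$
Insert the expansions of $p$ and $q$ in the Neumann series. This shows that $h$, and hence $h/h(0)$, has a complete expansion in powers of $\ell^{-1}$. The same equation shows that $\{h(s)p(s)+h(-s)q(s)\}_{>0}$ vanishes to all orders. Since $h/h(0)$ equals $1$ at $s=0$, its coefficients satisfy (\ref{eq-rec}). Finally, the physical function is $H^{\pi/4}(\ell,\tau(t_\ell))=H^{\pi/4}(\ell,0)+O(t_\ell)$.
\end{proof}

\subsection{Exponentially small terms}
We now pass from $\ell$ to $g$. Let $\lambda$ be a second, independent, small variable; if $\alpha=\pi$, take $\lambda=0$. Consider the system
\begin{equation}\label{eq-sys}
s_1\ell=g^{-1}+d,\qquad t=(\mu g\ell)^{2s_1}e^{-d}\lambda,\qquad d=s_1\ell-D\big(\ell,H^\alpha(\ell,\tau(t))\big).
\end{equation}
Suppose that $g$ is small, that $|\arg g-\alpha|<\pi/2-2\eta$, and that $|d-8\nu|\le1$. The first two equations define an admissible $\ell$ and a small $t$. Since $E'(0)=4\nu$, the right side of the third equation is $8\nu+O(|g|+|\lambda|)$. It is holomorphic in $d$. By Rouch\'e's theorem, the system has a unique solution $d$ in this disc, and $d$ is holomorphic in $(g,\lambda)$. Define
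$$\EE^\alpha(g,\lambda):=g^{3+2\nu}N\big(\ell,H^\alpha(\ell,\tau(t))\big)=\sum_{m\ge0}\EE_m^\alpha(g)\lambda^m.$$
This function is bounded and holomorphic, so $|\EE_m^\alpha(g)|\le C^{m+1}$.

By (\ref{eq-DN}) and (\ref{eq-t}), the physical values of $\ell$ and $t_\ell$ solve (\ref{eq-sys}) with $\alpha=\pi/4$ and $\lambda=g^{-2s_1}e^{-1/g}$. As $2s_1=1+2\nu$, we have for small $\gamma$
\begin{equation}\label{eq-trans}
\EE=\EE^{\pi/4}\big(g,\,g^{-1-2\nu}e^{-1/g}\big).
\end{equation}

We shall use two classical results; see \cite{LR}. An asymptotic expansion is {\it Gevrey} if the remainder after $n$ terms is at most $C^{n+1}n!\,|g|^n$ on each closed subsector.
\begin{itemize}
\item (Ramis--Sibuya) Let finitely many open sectors cover a punctured disc. Bounded holomorphic functions on these sectors, whose differences on the overlaps are $O(e^{-c/|g|})$ with $c>0$, have a common Gevrey expansion.
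\item (Watson) Let a holomorphic function have a Gevrey expansion on a sector of opening greater than $\pi$, bisected by $\arg g=\vartheta$. Then the expansion is Borel summable in the direction $\vartheta$, and the function is its Borel sum.
\end{itemize}

By Lemma \ref{lem-rot} (3), the solutions of (\ref{eq-sys}) for two values of $\alpha$ differ by $O(e^{-c/|g|})$ on the common sector. The same is then true of the functions $\EE_m^\alpha$. The four values $\alpha=\pi/4$, $3\pi/4$, $5\pi/4$, $7\pi/4$ already give a covering of a punctured disc. Hence, for each $m$, all the $\EE_m^\alpha$ have one and the same Gevrey expansion. For $m=0$ we denote it by $\sum a_ng^n$. By Theorem \ref{thm-5}, it is the series computed in Section \ref{sec-3}.

By Lemma \ref{lem-rot} (1), the functions $\EE_m^\alpha$ with $\alpha\in(0,\pi)$ are restrictions of a single function $\EE_m$. For $m=0$ this holds for $\alpha\in(0,2\pi)$. Given $\vartheta$ in the relevant interval, use $\alpha=\vartheta\pm3\eta$ with $\eta$ small. The union of the two sectors has opening $\pi+2\eta$, so Watson's theorem applies. Together with (\ref{eq-trans}), this proves Theorem \ref{thm-1} (2,3). It also proves Assertion (1) for the Bose gas and the attractive gas.

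\subsection{The repulsive Fermi gas}\label{sec-rep}
Let $\nu=0$. The symbol is now $\sigma_\pm^{-1}$, with factor $K^{-1}$. Denote the transform variable by $\xi$, and define $\Phi_R$ and $y$ as in Section \ref{sec-2}. Put $\KK_R(\xi):=e^{-L\xi/2}/K(\xi)$ and $u_R:=Ky$. Then (\ref{eq-u}) holds for these functions, with $\sigma_\pm^{-1}$ in place of $\sigma_\pm$. It extends $u_R$ to a bounded holomorphic function on $|\arg\xi|<\pi$. We have $u_R\to\sqrt2$ at $0$, and
$$[u_R(-\xi)]=2i\sin(2\pi\xi)\,\KK_R(\xi)^2u_R(\xi)\quad\text{for}\quad\xi>0.$$

Define the large number $\ell'$ by $L=\ell'+2\log(\ell'/4)+2$. Take
$$\alpha=\pi,\qquad\ell=e^{-i\pi}\ell',\qquad s=e^{i\pi}\xi.$$
By (\ref{eq-K}) and the reflection formula, $\KK(s)=2\cos(\pi\xi)\KK_R(\xi)$. Hence $J(s)=2i\sin(2\pi\xi)\KK_R(\xi)^2$. This shows that $u(s):=u_R(\xi)$ belongs to $\NN(\pi,\ell,0)$, with $h(0)=\sqrt2=2n_0$.

Let $\Phi$ be defined by (\ref{eq-Phi}) with $H=H^\pi(\ell,0)$. The first form of (\ref{eq-u}) and Lemma \ref{lem-1} give
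$$\Phi_R(\xi)=-4\cos(\pi\xi)\,\Phi(\xi).$$
Since $\Phi_R(0)=4\pi^2/\gamma$, we get $\Phi_0=-\pi^2/\gamma=g^{-1}$. Thus $\ell$ solves (\ref{eq-sys}) with $\alpha=\pi$ and $\lambda=0$. By (\ref{eq-norm}), $\Phi_2=\frac13\pi^2g^{-1}+\frac16g^{-3}\EE_0(g)$. Therefore
$$\epsilon=\frac{\gamma^3}{8\pi^4}\big(2\pi^2\Phi_0-4\Phi_2\big)=\frac{\pi^2\EE_0(g)-\gamma^2}{12}.$$
So $\EE=\EE_0(g)$ with $\arg g=\pi$. The proof of Theorem \ref{thm-1} is complete.\hfill$\square$

\section{Estimate of the coefficients of high order}\label{sec-6}
For small $g>0$, we compare $\EE_0(g)$ with $\EE_0(e^{2\pi i}g)$. These correspond to $\alpha=\pi/4$ and to $\alpha=-\pi/4$, with $\tau=0$. By Lemma \ref{lem-rot} (2), passing from the first to the second amounts to replacing $\tau=0$ by $2\tau(t)$, where $t=t_\ell$.

Let $\delta$ denote the resulting change. By (\ref{eq-op}) and (\ref{eq-est}), at fixed $\ell$,
$$\delta h=-\frac{2\tau_1(t)}{s+s_1}+O(t/\ell),\quad\text{so}\quad\delta H=-2it\,\frac{sE(s)}{s+s_1}+O(t/\ell).$$
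To keep $g$ fixed, we must also change $\ell$. Since $D(\ell,H^{\pi/4}(\ell,0))$ has derivative $s_1+O(\ell^{-1})$, we have $\delta\ell=O(t)$. We may thus linearize (\ref{eq-DN}) with an error $O(\ell^4t^2)$. The expansions of Section \ref{sec-3} hold in a sector, so they may be differentiated in $\ell$.

Let $\nu=\frac12$. Then $\delta H_1$ and $\delta H_2$ are both $-2it+O(t/\ell)$. Keeping $g^{-2}=\ell^2-4\ell H_1$ fixed gives
$$\delta\ell=\big(2+8\ell^{-1}+O(\ell^{-2})\big)\delta H_1.$$
The terms of order $\ell^3\delta H_1$ cancel, and we find
\begin{align*}
\delta N&=(4\ell^3-80\ell^2)\,\delta\ell-(8\ell^3-64\ell^2)\,\delta H_1+32\ell^2\delta H_2+O(\ell t)\\
&=-64\ell^2\delta H_1+32\ell^2\delta H_2+O(\ell t)=64i\ell^2t+O(\ell t).
\end{align*}
Here $t=16\ell^2e^{-\ell}$ and $\ell=g^{-1}+4+O(g)$. Multiplying by $g^4$ yields
\begin{equation}\label{eq-dB}
\EE_0(e^{2\pi i}g)-\EE_0(g)=1024\,i\,e^{-4}e^{-1/g}\{1+O(g)\}.
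\end{equation}

Let $\nu=0$. Then $\delta H_2=8it+O(t/\ell)$ and $\delta\ell=(2+O(\ell^{-2}))\delta H_1$. Hence
$$\delta N=(\tfrac38\ell^2-3\ell)\,\delta\ell-(\tfrac34\ell^2-6\ell)\,\delta H_1+3\ell\,\delta H_2+O(t)=24i\ell t+O(t).$$
Here $t=\frac14\ell e^{-\ell/2}$ and $\ell=2g^{-1}+O(g)$. Multiplying by $g^3$ yields
\begin{equation}\label{eq-dF}
\EE_0(e^{2\pi i}g)-\EE_0(g)=24\,i\,g\,e^{-1/g}\{1+O(g)\}.
\end{equation}

For a small $g_0>0$, the function $\EE_0$ is bounded and holomorphic on the slit disc $0<|g|\le g_0$, $0\le\arg g\le2\pi$. Apply Cauchy's formula at a point $g<0$ and expand $(x-g)^{-1}$ in powers of $g$. We obtain
$$a_n=\frac1{2\pi i}\int_0^{g_0}\frac{\EE_0(x)-\EE_0(e^{2\pi i}x)}{x^{n+1}}\,dx+O(g_0^{-n}).$$
Now insert (\ref{eq-dB}) or (\ref{eq-dF}) and use
$$\int_0^{g_0}x^{j-n-1}e^{-1/x}dx=(n-j-1)!+O(g_0^{-n})\quad\text{for}\quad j=0,1,2.$$
This gives Assertions (4) and (5), and completes the proof of Theorem \ref{thm-2}.\hfill$\square$

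\end{document}
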